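\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\sfF}{\mathsf{F}}
\newcommand{\sfT}{\mathsf{T}}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfu}{\mathsf{u}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thms}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

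\begin{document}
\title[Conic Kähler-Einstein families and the fundamental group]{Complete families of conic Kähler-Einstein metrics and the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p:(X,D)\to Y$ be a log smooth family whose fibers carry Kähler-Einstein metrics of negative curvature with arbitrary cone angles in $[0,2\pi]$ along $D$. We prove that the Weil-Petersson class of the family vanishes on $\pi_2(Y)$. It follows that such a family is isotrivial if $Y$ is projective and simply connected, and that a projective base with finite moduli map has large fundamental group. The fibers may be rational, and no Torelli property is assumed. The main tool is a converse to the canonical bundle formula which works in families: every log smooth klt pair with rational coefficients is the base of a Calabi-Yau fibration whose total space is an orbifold without boundary.
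\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Let $p:X\to Y$ be a proper holomorphic submersion of connected complex manifolds, with connected fibers of dimension $n\ge 1$. Let $D=\sum_{k=1}^r D_k$ be a sum of smooth divisors crossing normally, all of whose strata are submersive over $Y$. We call $p:(X,D)\to Y$ a \emph{log smooth family}. For $\beta=(\beta_1,\ldots,\beta_r)\in\R^r$ we set
\[
\Delta_\beta:=\sum_{k=1}^r(1-\beta_k)D_k,\qquad
\lambda_\beta:=p_*\big(c_1(K_{X/Y}+\Delta_\beta)^{n+1}\big)\in H^2(Y,\R).
\]

Suppose that $\beta\in(0,1)^r$ and that $K_{X/Y}+\Delta_\beta$ is ample on the fibers. Each fiber then has a Kähler-Einstein metric with cone angle $2\pi\beta_k$ along $D_k$ \cite{GP}. For $X$ compact Kähler, Guenancia \cite{Gue} showed that these metrics are the restrictions of a closed positive current $\rho$ with bounded potentials, extending a theorem of Schumacher \cite{Sch}. Thus $\lambda_\beta$ is the class of the Weil-Petersson current $p_*\rho^{n+1}\ge 0$. A motivation put forward in \cite{Gue} is that the Kähler-Einstein metrics ought to record how the fibers move in moduli. We prove that over a projective base this motion is controlled by the fundamental group.

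\begin{thmA}
Let $p:(X,D)\to Y$ be a log smooth family. Assume that for some $\beta\in[0,1]^r$ the class $K_{X/Y}+\Delta_\beta$ is ample on every fiber. Then:
\begin{enumerate}
\item[$\bullet$] For every $\beta'\in\R^r$, the class $\lambda_{\beta'}$ vanishes on $\pi_2(Y)$. Equivalently, it comes from $H^2(\pi_1(Y),\R)$.
\end{enumerate}
If moreover $Y$ is projective, then:
\begin{enumerate}
\item[$\bullet$] If $Z\to Y$ is a morphism from a connected projective manifold and $\pi_1(Z)\to\pi_1(Y)$ has finite image, the pairs $(X_y,D_y)$ parametrized by $Z$ are all isomorphic.
\item[$\bullet$] If the fibers depend on $v$ moduli, then $H^{2v}(\pi_1(Y),\R)\neq 0$.
\end{enumerate}
In particular, if $Y$ is projective and simply connected, all the fibers are isomorphic.
\end{thmA}

The first item says that the Weil-Petersson current is exact on the universal cover of $Y$. By the second one, a projective base whose moduli map is finite has large fundamental group in the sense of Kollár \cite{Kol}. Cusps ($\beta_k=0$) are allowed, so the theorem also applies to families of quasi-projective manifolds with a log canonically polarized compactification.

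\medskip

The known hyperbolicity theorems for bases of families \cite{VZ,CP,WW} concern the positivity of their cotangent bundle. They cannot exclude a simply connected base, as there are simply connected projective manifolds with ample cotangent bundle \cite{Deb}. Positivity of $\rho$ is now known in great generality \cite{LPWZ}, but it does not suffice either, see \S\ref{sharp}. When the period map of the family, or of a family of branched covers, is finite, the second item follows from Hodge theory. What happens without such a Torelli property is part of the problem of topological hyperbolicity studied by Lü, Sun and Zuo \cite{LSZ}.

Our proof is symplectic. Without boundary, the value of $\lambda_\beta$ on a sphere is, up to normalization, Polterovich's action-Maslov invariant of a Hamiltonian loop \cite{Pol}. McDuff \cite{McD00,McD10} studied invariants of this kind through the Seidel representation \cite{Sei,LMP}, and proved vanishing results under hypotheses on the quantum homology of the fiber. This is the closest earlier work to \S\ref{sec:sections}. That method sees the canonical class of the fiber, and our main difficulty is that it does not see a cone angle. We overcome it with the following result.

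\begin{thmB}
Let $p:(X,D)\to Y$ be a log smooth family and let $\beta\in(\Q\cap(0,1])^r$. There exist a complex orbifold $W$ and a projective surjective map $f:W\to X$ such that $W\to Y$ is an orbifold submersion with connected effective fibers and
\[
K_{W/Y}\sim_\Q f^*(K_{X/Y}+\Delta_\beta).
\]
\end{thmB}

When all the $1/\beta_k$ are integers, one can take the root stack \cite{Cad,AGV}. For other angles the fibers of $f$ have positive dimension. The point is that no auxiliary divisor is chosen. The usual covering tricks involve general ample divisors, and over a compact base these acquire singular fibers.

\medskip

Two limitations should be stated at once. We do not obtain isotriviality over simply connected \emph{non-compact} bases, and we do not treat pairs of log general type whose adjoint class is not nef.

\vspace{4mm}
\begin{center}
\textbf{Outline of the proof.}
\end{center}
\vspace{2mm}

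Pull the family back by a smooth map $S^2\to Y$. Imagine that the resulting bundle is swept out by a compact $n$-dimensional family $\mathcal S$ of disjoint pseudoholomorphic sections, of class $\sigma$. It is then diffeomorphic to $\mathcal S\times S^2$, and Künneth's formula gives
\begin{equation}\tag{$*$}\label{star}
a^{n+1}=(n+1)\,(a\cdot\sigma)\,(a^n\cdot F)
\end{equation}
for every class $a$ of degree two, where $F$ is the class of a fiber. The sections have trivial normal bundle, so $K_{X/Y}\cdot\sigma=0$. If they also avoid $D$, then \eqref{star} yields $\lambda_\beta=0$ on the sphere.

This picture is spoiled by bubbling. It survives at the level of Gromov-Witten invariants if the canonical class of the fiber is nef. In our situation the fibers may be rational, so there are bubbles of negative canonical degree. Passing to the relative theory of $(X,D)$ does not cure this, as $K_{X/Y}+D$ may be negative on curves contained in $D$. Only an intermediate class is known to be positive. The proof therefore goes as follows.

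\begin{enumerate}
\item[\emph{Step} 1.] Trade a coefficient $k/\ell$ for the coefficient $(\ell \bmod k)/\ell$ on a new smooth divisor, by passing to a bundle of weighted Fermat hypersurfaces. Iterating removes the boundary and proves Theorem B.
\item[\emph{Step} 2.] For a Hamiltonian bundle of orbifolds with nef canonical class, use the Seidel element to single out a section class $\sigma$. Deduce \eqref{star} from the associativity of the quantum product of the total space.
\item[\emph{Step} 3.] Push \eqref{star} down from $W$ to $X$, and reach all real angles by polynomiality in $\beta$.
\item[\emph{Step} 4.] Conclude with the ampleness of the CM line bundle.
\end{enumerate}

\section{Preliminaries}

\subsection{Families of orbifolds}\label{orb}
Orbifolds are understood as stacks: isotropy along divisors is allowed, and line bundles, forms and divisors are defined in the local uniformizing charts. A connected orbifold is \emph{effective} if some point has trivial isotropy.

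A \emph{log smooth family of orbifolds} $(V,E=\sum E_j)\to Y$ is a proper holomorphic map from an orbifold to a manifold, with connected effective fibers, together with divisors $E_j$, subject to the following condition. Each point has a chart with coordinates $(t,z)$ in which the map is $(t,z)\mapsto t$ and the $E_j$ that meet the chart are distinct hyperplanes $(z_i=0)$. The $E_j$ may be disconnected or empty.

A \emph{relative Kähler form} is a smooth closed real $2$-form on $V$ whose restriction to each fiber is Kähler. A relatively ample line bundle provides one: glue fiberwise positive metrics with a partition of unity on the base, and take the curvature.

\subsection{Quantum cohomology of orbifolds}\label{qh}
Let $(Q,\Omega)$ be a compact connected effective symplectic orbifold and $J$ a compatible almost complex structure. We denote by $\HH$ its Chen-Ruan cohomology with real coefficients \cite{CR04}. This finite dimensional algebra is graded by non-negative rational numbers, and contains $H^*(Q,\R)$ as a subalgebra. As $Q$ is effective, every twisted sector has positive age, so that
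\begin{equation}\label{H0}
\HH^0=\R\cdot 1.
\end{equation}
We write $\int u$ for the Poincaré pairing of $u\in\HH$ with $1$. On $H^*(Q,\R)$ it is the usual integral.

Call a class $A\in H_2(Q,\Q)$ \emph{effective} if it is represented by a $J$-holomorphic orbifold stable map of genus zero. Non-zero effective classes have positive area $\Omega\cdot A$, and by Gromov compactness only finitely many have area below a given bound. The small quantum product is a formal sum
\[
u*v=\sum_{A\ \mathrm{effective}}(u*v)_A\,q^A,\qquad (u*v)_A\in\HH,
\]
extended linearly to formal series in the $q^A$. We use the following properties \cite[\S 3.4]{CR02}.

\begin{enumerate}
\item[(Q1)] The product is associative with unit $1$, and classes in $H^2(Q,\R)$ are central. The term $(u*v)_0$ is the Chen-Ruan product $uv$.
\item[(Q2)] \emph{Degree.} For homogeneous $u,v$, the class $(u*v)_A$ has degree $\deg u+\deg v-2c_1(Q)\cdot A$.
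\item[(Q3)] \emph{Fundamental class.} If $A\neq0$, then $\int(u*v)_A=0$.
\item[(Q4)] \emph{Divisor.} If $A\ne0$, there is an endomorphism $G_A$ of $\HH$ such that $(a*u)_A=(a\cdot A)\,G_A(u)$ for all $a\in H^2(Q,\R)$.
\end{enumerate}

Assume now that $\pi:Q\to S^2$ is a locally trivial bundle with symplectic fibers, oriented compatibly with $S^2$. Since $\Omega$ is closed, parallel transport along the $\Omega$-orthogonal of the fibers presents $Q$ as the bundle defined by a loop of Hamiltonian diffeomorphisms of a fiber $M$ (see \cite[Chapter 6]{MS}; the argument is unchanged for effective orbifolds). Let $F\in H^2(Q,\Q)$ be the pull-back of the positive generator of $H^2(S^2,\Z)$. A \emph{section class} is a class $\sigma$ with $F\cdot\sigma=1$, and we put
\[
S_\sigma:=(F*F)_\sigma\in\HH.
\]
By the divisor axiom, the pairing of $S_\sigma|_M$ with a class $u$ on $M$ is the one-point invariant of $Q$ in class $\sigma$ whose insertion is the push-forward of $u$. These are the coefficients of the Seidel element. The next result is due to Seidel \cite{Sei}, Lalonde, McDuff and Polterovich \cite{LMP} and McDuff \cite{McD00} for manifolds. We use the extension to orbifolds given by Tseng and Wang.

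\begin{thms}[\cite{TW}]
The element $\sum_{F\cdot\sigma=1}S_\sigma|_M\;t^{\,\Omega\cdot\sigma}$ is invertible in the orbifold quantum cohomology of $M$, with coefficients in the Novikov field in the variable $t$.
\end{thms}

\subsection{The CM class}\label{cm}
We need the following consequence of the projectivity of the moduli space of stable pairs and of the ampleness of its CM line bundle. The map $\mu$ below is the Stein factorization of the moduli map.

\begin{thms}[\cite{KP,PX}]
Let $p:(X,D)\to Y$ be a log smooth family over a projective manifold, and let $\beta\in(\Q\cap(0,1))^r$ be such that $K_{X/Y}+\Delta_\beta$ is relatively ample. There is a surjective morphism $\mu:Y\to Y'$ onto a projective variety, whose fibers are the maximal connected subvarieties over which the pairs $(X_y,\Delta_{\beta}|_{X_y})$ are mutually isomorphic, such that $\lambda_\beta$ is the pull-back of an ample class.
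\end{thms}

The number of moduli in Theorem A is $v:=\dim Y'$.

\section{Removing the cone angles}\label{sec:remove}

\subsection{One step of the construction}
Let $(V,\sum_{j\ge1}E_j)\to Y$ be a log smooth family of orbifolds and let $0<k<\ell$ be integers. Write
\[
\ell=ck+k',\qquad 0\le k'<k,\qquad e:=\ell-k.
\]
Note that $c\ge1$ and $e\ge1$.

\begin{prop}\label{step}
There exist an orbifold $V'$, a projective surjective map $f:V'\to V$ and a divisor $H$ on $V'$ such that $(V',H+\sum_{j\ge2}f^*E_j)\to Y$ is a log smooth family of orbifolds and
\begin{equation}\label{cbf}
K_{V'/Y}+\frac{k'}{\ell}H\sim_\Q f^*\Big(K_{V/Y}+\frac k\ell E_1\Big).
\end{equation}
\end{prop}

\begin{proof}
Put $L=\mathcal O_V(E_1)$, and let $\widehat V$ be the complement of the zero section in $L^{-1}$. The canonical section of $L$ is a function $s$ on $\widehat V$, linear along the fibers. Let $(x,y)=(x,y_1,\ldots,y_e)$ be coordinates on $\CC^{1+e}$. The torus $(\CC^*)^2$ acts on $\widehat V\times(\CC^{1+e}\smallsetminus\{0\})$ by
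\[
(\xi,\eta)\cdot(w,x,y)=(\eta^\ell\xi^{-c}w,\ \xi x,\ \eta y).
\]
Denote the quotient by $\PP$. The characters $\xi$ and $\eta$ define line bundles $L_\xi$ and $L_\eta$ on $\PP$, of which $x$ and the $y_i$ are respectively sections, and
\begin{equation}\label{rel}
L_\eta^{\ell}\simeq L_\xi^{c}\otimes L.
\end{equation}

Over a chart $U$ of $V$ on which $L$ is trivial, $\PP$ is the product of $U$ with the quotient of $\CC^{1+e}\smallsetminus\{0\}$ by $G=\{\eta^\ell=\xi^c\}$. The subgroup $\{(\tau^\ell,\tau^c):\tau\in\CC^*\}$ has finite index in $G$. Hence $\PP\to V$ is a bundle whose fiber is a finite quotient of a weighted projective space, and $L_\eta$ is relatively ample. We define
\[
V':=\big\{\,s\,x^c=y_1^\ell+\cdots+y_e^\ell\,\big\}\subset\PP,\qquad H:=V'\cap(x=0).
\]
Both sides of the equation are sections of $L_\eta^\ell$. There are three things to check.

\begin{enumerate}
\item[$a.$] \emph{Log smoothness.}

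\noindent
Take coordinates $(t,z)$ as in \S\ref{orb}, with $E_1=(z_1=0)$. Before dividing by $G$, the space $V'$ is an open subset of the product of the space of the remaining coordinates $(t,z_2,z_3,\ldots)$ with
\[
\Sigma=\Big\{z_1x^c=\sum y_i^\ell\Big\}\subset\CC\times(\CC^{1+e}\smallsetminus\{0\}).
\]
Where $x\neq0$ one can solve for $z_1$. Where $x=0$ some $y_i$ is non-zero and one can solve for it, so $x$ belongs to a coordinate system on $\Sigma$. Thus $\Sigma$ and $\Sigma\cap(x=0)$ are smooth. Over a chart disjoint from $E_1$ we may take $s=1$; then $y\ne0$ on $V'$, and one again solves for some $y_i$. The group $G$ acts properly with finite stabilizers, fixes $(t,z)$ and preserves $(x=0)$. So $V'\to Y$ is an orbifold submersion, and $H+\sum_{j\ge2}f^*E_j$ has relative simple normal crossings. The divisor $f^*E_1$ is singular, but it is no longer part of the boundary.

\item[$b.$] \emph{The fibers of $V'\to Y$ are connected and effective.}

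\noindent
If $e\ge2$, the fibers of $f$ are ample hypersurfaces of positive dimension, hence connected. If $e=1$, each of them is a single $G$-orbit. So $f$ is surjective, and the fibers of $V'\to Y$ are connected. A point with $x\neq0$ and $y\neq0$ which lies over a point of $V$ with trivial isotropy has trivial isotropy. Every fiber of $V'\to Y$ contains such points.

\item[$c.$] \emph{The canonical bundle.}

\noindent
The Euler sequence $0\to\mathcal O\to L_\xi\oplus L_\eta^{\oplus e}\to T_{\PP/V}\to0$ and adjunction give, in additive notation,
\[
K_{V'/V}=-L_\xi-eL_\eta+\ell L_\eta=kL_\eta-L_\xi.
\]
On $V'$ we have $L_\xi=\mathcal O(H)$. By \eqref{rel},
\[
\ell K_{V'/V}=k\,f^*L+(ck-\ell)H=k\,f^*E_1-k'H,
\]
which is \eqref{cbf}.\qedhere
\end{enumerate}
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem B]
Write $1-\beta_j=k_j/\ell$ with a common denominator, so that $0\le k_j<\ell$. Start from $(X,D)$. As long as some numerator is positive, apply Proposition \ref{step} to the corresponding divisor. By \eqref{cbf}, the new relative adjoint class is the pull-back of the old one. The denominator is unchanged and the sum of the numerators drops. After finitely many steps all the numerators vanish, and we have reached $W$.
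\end{proof}

\begin{rema}\label{kahler}
If $X\to Y$ has a relative Kähler form, then so has $W\to Y$ over any relatively compact open subset of $Y$. At each step, take a metric on $L_\eta$ with positive curvature along the fibers of $\PP\to V$, and add to its curvature a large multiple of the previous form.
\end{rema}

\begin{rema}
For the coefficient $1-1/\ell$ we have $e=1$, the divisor $H$ is empty, and $V'$ is the root stack. For the coefficient $1/3$ we get the cubics $s\,x^3=y_1^3+y_2^3$, and \eqref{cbf} is Kodaira's formula for a fiber of type IV. The coefficient $2/5$ takes two steps, with equations $s\,x^2=y_1^5+y_2^5+y_3^5$ and $s\,x^5=y_1^5+\cdots+y_4^5$. In general the successive exponents $c_i$ are the digits of Pierce's expansion \cite{Pie}
\[
\frac k\ell=\frac1{c_1}-\frac1{c_1c_2}+\frac1{c_1c_2c_3}-\cdots
\]
\end{rema}

\section{Bundles of minimal orbifolds over the sphere}\label{sec:sections}

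\subsection{Setting}
Let $W\to Y$ be a log smooth family of orbifolds without boundary, of relative dimension $N$, with a relative Kähler form $\om$. We assume that $K_{W/Y}$ is nef on every fiber. Let $g:S^2\to Y$ be a smooth map, and let $\pi:Q\to S^2$ be the pulled-back bundle. We keep the notation $\om$ on $Q$, and we write $K\in H^2(Q,\Q)$ for the class induced by $c_1(K_{W/Y})$. This section is devoted to the following statement.

\begin{prop}\label{identity}
There is a section class $\sigma\in H_2(Q,\Q)$ such that $K\cdot\sigma=0$ and, for all $a\in H^2(Q,\R)$,
\begin{equation}\label{eq:id}
\int_Qa^{N+1}=(N+1)\,(a\cdot\sigma)\int_Qa^NF.
\end{equation}
\end{prop}

Split $TQ$ as the sum of the vertical bundle and its $\om$-orthogonal. Let $J$ be the given complex structure on the first summand, and the lift of the complex structure of $S^2=\PP^1$ on the second. For $C$ large, $\Omega:=\om+C\pi^*\om_{\rm FS}$ is a symplectic form compatible with $J$, and
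\begin{equation}\label{c1}
c_1(Q)=2F-K.
\end{equation}
The map $\pi$ is $J$-holomorphic. Hence $F\cdot A$ is a non-negative integer for every effective class $A$. If it is zero, we call $A$ \emph{vertical}. In that case $A$ is represented by a holomorphic curve in a fiber, and nefness gives
\begin{equation}\label{vert}
K\cdot A\ge0\qquad\text{for every vertical effective class }A.
\end{equation}

\subsection{A distinguished section class}
The following lemma is an orbifold version of McDuff's observation that the Seidel element of a non-uniruled manifold has a non-zero component along the unit \cite{McD09}.

\begin{lemm}\label{seidel}
Let $\tau$ be a section class with $S_\tau\neq0$. Then $K\cdot\tau\ge0$, and $S_\tau\in\R\cdot1$ if equality holds. Moreover, equality holds for at least one such $\tau$.
\end{lemm}

\begin{proof}
By (Q2) and \eqref{c1}, $S_\tau$ has degree $4-2(2-K\cdot\tau)=2K\cdot\tau$. Degrees are non-negative, so the first assertion follows, using \eqref{H0}.

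Compute the quantum product of a fiber $M$ with its integrable complex structure. Since $K_M$ is nef, (Q2) shows that every term of $u*v$ has degree at least $\deg u+\deg v$. Only finitely many degrees occur, so a series whose coefficients all have positive degree is nilpotent. The Seidel element is invertible, so one of its coefficients has degree zero.
\end{proof}

Among the section classes with $K\cdot\sigma=0$ and $S_\sigma\neq0$, we fix one, $\sigma$, \emph{of least area}. We write $S_\sigma=\nu\cdot1$, with $\nu\in\R^*$.

\begin{lemm}\label{indec}
Suppose that $\sigma=\tau+A_1+\cdots+A_j$, where $\tau$ is a section class with $S_\tau\ne0$ and the $A_i$ are vertical effective classes. Then $\tau=\sigma$ and all the $A_i$ vanish.
\end{lemm}

\begin{proof}
By Lemma \ref{seidel} and \eqref{vert}, $K$ is non-negative on each summand. As $K\cdot\sigma=0$, we get $K\cdot\tau=0$. Hence $\Omega\cdot\tau\ge\Omega\cdot\sigma$ by the choice of $\sigma$, and the $A_i$ have zero area.
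\end{proof}

\subsection{The intersection formula}
For $u\in\HH$, we sort the terms of the operator $u*{}$ by their degree over the sphere:
\[
u*{}=\sfu_0+\sfu_1+\sfu_2+\cdots,\qquad\sfu_j(w):=\sum_{F\cdot A=j}(u*w)_A\,q^A.
\]
We write $\sfF_j$ and $\sfa_j$ when $u=F$ and $u=a$. By (Q4), $\sfF_0$ is the classical product with $F$. In particular $\sfF_0^2=0$. By definition,
\[
\sfF_1\sfF_0(1)=\sfF_1(F)=\sum_{F\cdot\tau=1}S_\tau\,q^\tau=:S.
\]
The operators $u*{}$ and $F*{}$ commute by (Q1). In degrees $0$ and $1$ over the sphere, this reads
\begin{equation}\label{comm}
[\sfu_0,\sfF_0]=0,\qquad[\sfu_0,\sfF_1]=[\sfF_0,\sfu_1].
\end{equation}

The operator $\sfF_1$ may involve section classes of negative $K$-degree. The next lemma shows that they disappear after composing with $\sfF_0$ on both sides.

\begin{lemm}\label{T}
The operator $\sfT:=\sfF_0\sfF_1\sfF_0$ satisfies $\sfT(u)=\sfu_0(FS)$ for all $u\in\HH$. If we write $\sfT=\sum_A\sfT_A\,q^A$, then:
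\begin{enumerate}
\item[$(i)$] $\sfT_A=0$ unless $A$ is the sum of a section class $\tau$ with $S_\tau\ne0$ and a vertical effective class;
\item[$(ii)$] $\sfT_\sigma=\nu\,\sfF_0$.
\end{enumerate}
\end{lemm}

\begin{proof}
By \eqref{comm} and $\sfF_0^2=0$, we have $[\sfu_0,\sfT]=\sfF_0[\sfF_0,\sfu_1]\sfF_0=0$. Therefore
\[
\sfT(u)=\sfT\sfu_0(1)=\sfu_0\sfT(1)=\sfu_0(FS).
\]
This gives $(i)$. By Lemma \ref{indec}, the coefficient of $q^\sigma$ on the right is the classical product $uFS_\sigma=\nu Fu$, which gives $(ii)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{identity}]
Let $a\in H^2(Q,\R)$. For a section class $A$, (Q4) says that $(a*u)_A=(a\cdot A)(F*u)_A$. Hence
\[
\sfF_0\,\sfa_1\,\sfF_0=\sum_A(a\cdot A)\,\sfT_A\,q^A.
\]
On the other hand, \eqref{comm} and the Leibniz rule give
\[
[\sfa_0^{N+1},\sfF_1]=\sum_{i+j=N}\sfa_0^i\,[\sfF_0,\sfa_1]\,\sfa_0^j.
\]
We compose on the right with $\sfF_0$, which commutes with $\sfa_0$ and has square zero:
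\[
\sfa_0^{N+1}\sfF_1\sfF_0-\sfF_1\sfF_0\,\sfa_0^{N+1}=\sum_{i+j=N}\sfa_0^i\,(\sfF_0\,\sfa_1\sfF_0)\,\sfa_0^j.
\]
Apply both sides to $1$ and integrate. By (Q3), the integral vanishes on the image of $\sfF_1$. We are left with
\begin{equation}\label{master}
\int\sfa_0^{N+1}(S)=\sum_{i+j=N}\ \sum_A(a\cdot A)\,q^A\int\sfa_0^i\,\sfT_A\,\sfa_0^j(1).
\end{equation}

Now compare the coefficients of $q^\sigma$. On each side, every contribution comes from a decomposition of $\sigma$ as in Lemma \ref{indec}; for the right hand side this uses Lemma \ref{T}$(i)$. So only the classical part of each factor $\sfa_0$ contributes, together with $S_\sigma$ on the left and $\sfT_\sigma$ on the right. By Lemma \ref{T}$(ii)$ we obtain
\[
\nu\int_Qa^{N+1}=(N+1)\,(a\cdot\sigma)\,\nu\int_Qa^NF.
\]
Since $\nu\neq0$ and $\sigma$ does not depend on $a$, the proposition follows.
\end{proof}

\section{The Weil-Petersson class on spheres}

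We return to a log smooth family $p:(X,D)\to Y$ of relative dimension $n$. Given a smooth map $g:S^2\to Y$, we denote by $X_g\to S^2$ the pulled-back bundle. Classes on $X$ and their pull-backs to $X_g$ are denoted by the same symbol.

\begin{theo}\label{pairs}
Assume that $p$ has a relative Kähler form, and that $K_{X/Y}+\Delta_\beta$ is nef on every fiber for some $\beta\in(\Q\cap(0,1])^r$. Then there is a section class $\bar\sigma\in H_2(X_g,\Q)$ such that $(K_{X/Y}+\Delta_\beta)\cdot\bar\sigma=0$ and, for all $\alpha\in H^2(X_g,\R)$,
\begin{equation}\label{eq:pairs}
\int_{X_g}\alpha^{n+1}=(n+1)\,(\alpha\cdot\bar\sigma)\int_{X_g}\alpha^nF.
\end{equation}
In particular, $\int_{S^2}g^*\lambda_\beta=0$.
\end{theo}

\begin{proof}
Replace $Y$ by a relatively compact connected neighborhood of $g(S^2)$. Let $f:W\to X$ be given by Theorem B, and let $N=n+m$ be the relative dimension of $W\to Y$. This family has a relative Kähler form $\om$ by Remark \ref{kahler}, and $K_{W/Y}$ is nef on its fibers. Let $Q$ and $\sigma$ be as in Proposition \ref{identity}. We still write $f$ for the map $Q\to X_g$, and we set $\bar\sigma:=f_*\sigma$. This is a section class, and
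\[
(K_{X/Y}+\Delta_\beta)\cdot\bar\sigma=K\cdot\sigma=0.
\]

Let $d>0$ be the integral of $\om^m$ over a general fiber of $f$. Then $\int_Qf^*\theta\wedge\om^m=d\int_{X_g}\theta$ for every class $\theta$ of top degree on $X_g$. We apply \eqref{eq:id} to $a=f^*\alpha+\ep[\om]$ and compare the coefficients of $\ep^m$. The term containing $[\om]\cdot\sigma$ has the factor $f^*(\alpha^{n+1}F)$, which vanishes for degree reasons. What remains is
\[
\binom{N+1}{m}\,d\int_{X_g}\alpha^{n+1}=(N+1)\binom Nm\,d\,(\alpha\cdot\bar\sigma)\int_{X_g}\alpha^nF.
\]
As $(N+1)\binom Nm=(n+1)\binom{N+1}m$, this is \eqref{eq:pairs}. The last assertion is the case $\alpha=c_1(K_{X/Y}+\Delta_\beta)$.
\end{proof}

We can now deal with irrational angles and with cusps.

\begin{coro}\label{real}
Assume that $K_{X/Y}+\Delta_\beta$ is ample on every fiber for some $\beta\in[0,1]^r$. Then $\int_{S^2}g^*\lambda_{\beta'}=0$ for all $\beta'\in\R^r$ and all $g:S^2\to Y$.
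\end{coro}

\begin{proof}
We may assume $g$ smooth. The ampleness of $K_{X/Y}+\Delta_{\beta'}$ on $X_y$ is an open condition on $(y,\beta')$. As $g(S^2)$ is compact, it holds on $Y_0\times B$, where $Y_0$ is a connected neighborhood of $g(S^2)$ and $B$ is an open neighborhood of $\beta$ in $\R^r$. The open set $B\cap(0,1)^r$ is not empty. For each of its rational points $\beta'$, the $\Q$-line bundle $K_{X/Y}+\Delta_{\beta'}$ provides a relative Kähler form over $Y_0$, and Theorem \ref{pairs} gives $\int_{S^2}g^*\lambda_{\beta'}=0$. This integral is a polynomial in $\beta'$, so it vanishes identically.
\end{proof}

\section{Complete families}

\begin{proof}[Proof of Theorem A]
Put $\Gamma=\pi_1(Y)$ and let $\chi:Y\to B\Gamma$ be the classifying map. Hopf's exact sequence
\[
0\longrightarrow H^2(\Gamma,\R)\stackrel{\chi^*}{\longrightarrow}H^2(Y,\R)\longrightarrow\mathrm{Hom}(\pi_2(Y),\R)
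\]
and Corollary \ref{real} give the first item.

Assume now that $Y$ is projective. By compactness, we can perturb $\beta$ so that its entries are rational, pairwise distinct and in $(0,1)$, while keeping relative ampleness. An isomorphism between two pairs $(X_y,\Delta_\beta|_{X_y})$ then preserves each $D_k$. By \S\ref{cm} and the first item,
\[
\mu^*h=\lambda_\beta=\chi^*u
\]
for an ample class $h$ on $Y'$ and a class $u\in H^2(\Gamma,\R)$.

Let $j:Z\to Y$ be as in the second item, and let $\Gamma_Z\subset\Gamma$ be the image of $\pi_1(Z)$. Up to homotopy, $\chi\circ j$ factors through $B\Gamma_Z$. Since $H^2(\Gamma_Z,\R)=0$, we get $(\mu\circ j)^*h=0$. As $h$ is ample, $\mu\circ j$ contracts every curve of $Z$, so it is constant. This proves the second item.

Finally, $\mu$ is a surjection of projective varieties and $h^v>0$. Hence $\chi^*(u^v)=\mu^*(h^v)$ is a positive multiple of the class of a general fiber of $\mu$, which is not zero. So $u^v\neq0$ in $H^{2v}(\Gamma,\R)$.
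\end{proof}

\begin{rema}
The proof of the second item only uses that $H^2(\Gamma_Z,\R)=0$. It therefore also applies when $\Gamma_Z$ is virtually cyclic or virtually free.
\end{rema}

\section{Some remarks}

\subsection{The hypotheses are needed}\label{sharp}
\leavevmode

$\bullet$ \emph{Cone points must not collide.} On $\PP^1\times\PP^1\to\PP^1$, give the coefficient $3/4$ to three constant sections and the coefficient $1/8$ to the diagonal. Every fiber carries a hyperbolic conic metric. Yet the family is not isotrivial, and its Weil-Petersson class has degree $3/32$. It fails to be log smooth over three points.

\smallskip
$\bullet$ \emph{The sign of the curvature matters.} Let $X\to\PP^1$ be the first Hirzebruch surface and $D$ its negative section. This family is log smooth, and $(K_{X/\PP^1}+bD)^2=2b-b^2$ is not zero for $0<b\le1$.

\smallskip
$\bullet$ \emph{There is no twisted version.} The positivity theorem of \cite{Gue} allows one to add a semipositive class $\{\gamma\}$ to the adjoint class. Theorem A does not. Let $Y\subset\PP^3$ be a smooth quintic, and let $X\to Y$ be obtained by blowing up the diagonal in $Y\times Y$. The class $c_1(K_{X/Y})+\{\gamma\}$ is Kähler for a suitable Kähler form $\gamma$. The base is simply connected, but the fibers depend on two moduli because $\mathrm{Aut}(Y)$ is finite.

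\subsection{Open bases?}
It is natural to ask whether the second item of Theorem A holds for quasi-projective bases. The first item does hold there. It says that on a simply connected base the Weil-Petersson class is zero, so that its extension to a compactification is supported at infinity. To conclude one would have to control the contribution of each degenerate fiber.

After resolving a stable degeneration, the pull-back of the adjoint class has the form $K+\Delta$ with some \emph{negative} coefficients. The same happens for pairs which are not minimal. The construction of \S\ref{sec:remove} does not reach this range: it replaces a coefficient $b$ by $1-cb$, which exceeds $1$ when $b<0$. We leave this case open.

\end{document}
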